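\documentclass[10pt,fleqn]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcounter{rmkctr}
\newcommand{\rmk}{\refstepcounter{rmkctr}\smallskip\noindent{\bf\thermkctr. }}
\numberwithin{equation}{section}

\newcommand{\dy}{\partial}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\gb}{\nabla}
\newcommand{\sgb}{\nabla^\perp}
\newcommand{\Dom}{\mathscr{M}}
\newcommand{\Att}{\mathcal{A}}
\newcommand{\Nf}{\mathcal{N}}
\newcommand{\Tf}{\mathcal{T}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\Bl}{\mathcal{B}}
\newcommand{\Pl}{{\sf P}^{<}}
\newcommand{\Pe}{{\sf P}^\eps}
\newcommand{\Pz}{{\sf P}^0}
\newcommand{\FD}{\mathsf{D}}
\newcommand{\sm}{\mathfrak{e}}
\newcommand{\ZL}{\mathbb{Z}_L}

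\begin{document}

\title[Degrees of Freedom of Geostrophic Turbulence]%
{The Number of Degrees of Freedom\\ of Geostrophic Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Geostrophic balance, primitive equations, Navier--Stokes equations,
attractor dimension, near resonances}
\subjclass[2020]{Primary: 35B41, 37L30, 76U60, 76D05}

\begin{abstract}
We study the forced--dissipative rotating primitive equations in a periodic
box, together with their non-hydrostatic counterpart, the three-dimensional
Navier--Stokes--Boussinesq equations.
We show that every solution becomes geostrophically balanced once the Rossby
number is below a fixed negative power of the Grashof number.
In this regime the dimension of the global attractor is at most a constant
times the number of Fourier modes below the dissipation wavenumber of the
enstrophy cascade.
It therefore grows at most linearly with the Grashof number $G_0$ of the
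geostrophic forcing, and this order is attained.
The same argument removes the logarithm from the Constantin--Foias--Temam
bound for the two-dimensional periodic Navier--Stokes equations, giving the
sharp order $G_0^{2/3}$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

On large scales the atmosphere and the ocean stay close to geostrophic balance,
in which the motion is determined by a single scalar, the potential vorticity.
It has long been expected that this limits the number of variables that matter.
Leith \cite{leith} and Lorenz \cite{lorenz} expressed this by placing the
long-time dynamics on a {\em slow manifold\/}, on which inertia--gravity waves
have no life of their own.
Charney \cite{charney} argued that balanced flow, although three-dimensional,
cascades enstrophy as two-dimensional flow does \cite{kraichnan}.
If $\mu$ is the viscosity and $\eta$ the mean dissipation rate of potential
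enstrophy, the cascade should end at the wavenumber $k_\eta=(\eta/\mu^3)^{1/6}$.
Counting Fourier modes then suggests that {\em geostrophic turbulence\/} has
of the order of $k_\eta^3$ degrees of freedom.

Temam and Wirosoetisno \cite{tw} showed that viscosity brings the solutions of
the primitive equations close to geostrophic balance as $t\to\infty$ when the
Rossby parameter $\eps$ is small, and, for Gevrey forcing, exponentially close
to a finite-dimensional slow manifold.
Their work leaves two questions open which are central for turbulent flow.
The first is how small $\eps$ has to be at a given Reynolds number.
Their constants rest on the global regularity theory of
\cite{cao-titi,kobelkov,petcu}, in which the best $H^1$ bounds known to us are
exponential in the data \cite{kashiwabara}.
The second is how many degrees of freedom the balanced flow has.
Their manifold has dimension of order $\eps^{-3/4}$, which is unrelated to
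$k_\eta$ and diverges as $\eps\to0$.

We address both questions.
Theorem~\ref{t:bal} shows that it suffices for $\eps$ to be {\em polynomially\/}
small in the Grashof number.
Every solution then enters a ball of polynomial radius in $H^2$, and its
ageostrophic part becomes of order $\eps$.
Theorem~\ref{t:dim} shows that the attractor then has dimension at most
$C(1+k_\eta^3)$, and hence at most $C(1+G_0)$, where $G_0$ is the Grashof number
of the geostrophic part of the forcing.
Kolmogorov flows attain this order.
Both theorems hold in every periodic box.
They also hold without the hydrostatic approximation, where they apply to all
Leray--Hopf solutions of a three-dimensional Navier--Stokes system.

The barotropic solutions of these equations solve the two-dimensional
Navier--Stokes equations.
For those, Constantin, Foias and Temam \cite{cft} bounded the dimension by
$CG_0^{2/3}(1+\log G_0)^{1/3}$, and Liu \cite{liu} gave examples of dimension at
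least $cG_0^{2/3}$.
As far as we know, it has remained open whether the logarithm is needed;
it is still present, for example, in \cite{fkm}.
Theorem~\ref{t:2d} removes it.
The proof is short and can be read independently, in
\S\ref{s:trace}--\ref{s:2d}.

\medskip
The attractor of the primitive equations was constructed in \cite{ju} and shown
to be finite-dimensional in \cite{chueshov,ju-temam}, without a bound of the
physically expected order.
Attractors of a three-dimensional quasi-geostrophic model were studied in
\cite{wang}.
Matching upper and lower bounds in three dimensions are known for regularised
models \cite{ikz}; we know of none for an unregularised fluid system with
three-dimensional dynamics.
Global regularity of the Boussinesq equations at small $\eps$ is due to Babin,
Mahalov and Nicolaenko \cite{bmn}.
Their estimate of resonant wave triads has the critical strength of the
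two-dimensional nonlinearity, and a critical estimate leads to exponential
constants.

To obtain polynomial constants we need a subcritical estimate, and it must cover
near resonances as well as exact ones.
That lattice-point counting can give subcritical estimates was shown by Kishimoto
and Yoneda \cite{ky} for exact resonances in unstratified rotating flow.
Here we show that the nearly resonant wavevectors lie {\em exactly\/} on
algebraic curves, and then apply the theorem of Bombieri and Pila \cite{bp}.
That waves do not drive the potential vorticity is classical
\cite{bartello,embid-majda}, and the use of this fact to prove decay of the waves
comes from \cite{tw}.
For the dimension we follow the volume-contraction method of \cite{cft,temam},
with a time-dependent metric as in \cite{ghidaglia}.
Our metric measures balanced perturbations by their enstrophy and waves by their
energy.
The lower bound follows the pattern of \cite{meshalkin-sinai,liu}.

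\medskip
Section~\ref{s:eq} sets out the equations.
In Section~\ref{s:nm} we introduce the normal modes and estimate the nearly
resonant interactions.
Section~\ref{s:bal} treats balance, and Section~\ref{s:dim} the dimension.
The counting lemma is proved in the appendix.

\section{The Equations of Motion}\label{s:eq}

\subsection{Setup}

For $0\le\delta\le\frac12$ we consider
\begin{equation}\label{q:sys}\begin{aligned}
 &\dy_tv+u\cdot\gb v+\frac1\eps\,(v^\perp+\gb_2p)=\mu\Delta v+f_v,\\
 &\delta^2(\dy_tw+u\cdot\gb w-\mu\Delta w)+\frac1\eps\,(\dy_zp+\rho)=0,\\
 &\dy_t\rho+u\cdot\gb\rho-\frac1\eps\,w=\mu\Delta\rho+f_\rho,
 \qquad\gb\cdot u=0.
\end{aligned}\end{equation}
Here $u=(v,w)$ is the velocity, $v^\perp=(-v_2,v_1)$, $\gb_2=(\dy_x,\dy_y)$ and
$\sgb=(-\dy_y,\dy_x)$.
For $\delta=0$ these are the primitive equations of \cite{tw}.
For $\delta>0$ they are the Navier--Stokes--Boussinesq equations with aspect ratio
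$\delta$, the viscosity being scaled as in \cite{li-titi}.

The domain $\Dom$ is a periodic box with arbitrary sides $L_1,L_2,L_3$, and
$\ZL$ is its lattice of wavevectors $k=(k',k_3)$.
As in \cite{tw}, all fields have zero mean, $v$, $p$ and $f_v$ are even in $z$,
and $w$, $\rho$ and $f_\rho$ are odd.
Thus $w=-\int_0^z\gb_2\cdot v$.
The forcing is independent of time.
Unless stated otherwise, $C$ and $c$ denote positive constants depending only on
$\Dom$.

\subsection{Canonical form}

Let $W=(v,\delta w,\rho)$, let $H$ be the $L^2$ closure of the smooth fields $W$
satisfying these constraints, and let $\mathbb{P}$ be the orthogonal projection
onto $H$.
We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and norm of $L^2$,
and $|W|_s=|(-\Delta)^{s/2}W|$.
Eliminating the pressure gives
\begin{equation}\label{q:dW}
 \dy_tW+\frac1\eps LW+B(W,W)-\mu\Delta W=f,
 \qquad B(W,\hat W):=\mathbb{P}(u\cdot\gb\hat W),
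\end{equation}
where $f=\mathbb{P}(f_v,0,f_\rho)$.
The operator $L$ is a skew-adjoint Fourier multiplier, and
$(B(W,\hat W),\hat W)=0$.

The Fourier coefficients of $w$ are $-j'\cdot v_j/j_3$ for $j_3\ne0$, and zero
otherwise.
Hence
\[
 |B(W,\hat W)_l|\le C\sum_{j+k=l}\frac{|j|\,|W_j|}{1+|j_3|}\;|k|\,|\hat W_k|.
\]
The function with coefficients $|j||W_j|/(1+|j_3|)$ has norm at most
$C|W|_{1+r}$ in $L^\infty_zH^r_{xy}$.
The one with coefficients $|k||\hat W_k|$ has norm at most $C|\hat W|_{1+r}$ in
$L^2_zH^r_{xy}$.
In two dimensions $H^{1/2}\cdot H^{1/2}\subset L^2$ and
$H^{9/8}\cdot L^2\subset L^2$.
It follows that, for $0\le s\le1$,
\begin{align}
 &|B(W,\hat W)|_s\le C\bigl(|W|_{s+3/2}|\hat W|_{3/2}
        +|W|_{3/2}|\hat W|_{s+3/2}\bigr),\label{q:B1}\\
 &|B(W,\hat W)|+|B(\hat W,W)|\le C\,|W|_{17/8}|\hat W|_1.\label{q:B2}
\end{align}
These bounds remain valid if any set of triads $(j,k,l)$ is omitted.
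Let $\Pl$ be the projection onto $|k|\le K$ and put $W^<=\Pl W$.
Every interaction in the following difference has an input of wavenumber greater
than $K/2$, so
\begin{equation}\label{q:B3}
 |B(W,W)-\Pl B(W^<,W^<)|_s\le CK^{-1/2}|W|_2|W|_{s+2},\qquad s=0,1.
\end{equation}

\subsection{Solutions and the attractor}

We assume that $f\in H^1$.
For $\delta=0$, a {\em solution\/} is the global strong solution with data in
$H^1$ given by \cite{cao-titi,kobelkov,petcu}; we use no bounds from that theory.
For $\delta>0$, it is any Leray--Hopf solution satisfying the energy inequality
from the initial time and from almost every later time.
If $W(t_0)\in H^1$ at such a time, $W$ coincides with the strong solution
starting there for as long as the latter exists.
The {\em attractor\/} $\Att$ is the set of values of all solutions that are
defined for $t\in\mathbb{R}$ and bounded in $L^2$.

Replacing $(t,W,f,\eps)$ by $(\mu t,W/\mu,f/\mu^2,\eps\mu)$ reduces \eqref{q:dW}
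to the case $\mu=1$.
We make this reduction in all proofs, and write $\Lambda:=L/\eps-\Delta$.

\section{Normal Modes}\label{s:nm}

\subsection{Fast and slow variables}

The linearised potential vorticity is
\[
 q=q(W):=\zeta-\dy_z\rho,\qquad\zeta:=\sgb\cdot v.
\]
With $\psi:=\Delta^{-1}q$, the {\em slow\/} and {\em fast\/} parts of $W$ are
\[
 W^0=\Pz W:=(\sgb\psi,0,-\dy_z\psi),\qquad W^\eps=\Pe W:=W-W^0.
\]
For any $Z\in H$ we have
\begin{equation}\label{q:dual}
 (Z,W^0)=-(q(Z),\psi),\qquad (Z,-\Delta W^0)=(q(Z),q),
\end{equation}
the second for $Z\in H^1$.
Thus $\Pz$ is an orthogonal projection, $q(W^\eps)=0$, $|W^0|_1=|q|$ and
$|W^0|_2=|\gb q|$.
Also $LW^0=0$ and $q(LW)=0$.

Modes with $k_3=0$ are slow, by the symmetry in $z$.
For $k_3\ne0$, the multiplier $L$ has three orthonormal eigenvectors.
Their eigenvalues are $\im\sigma\omega(k)$ with $\sigma\in\{0,\pm1\}$, where
\begin{equation}\label{q:om}
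 \omega(k)^2=\frac{k_3^2+|k'|^2}{k_3^2+\delta^2|k'|^2},\qquad
 1\le\omega(k)\le\frac{|k|}{|k_3|}.
\end{equation}
We call the modes with $\sigma\ne0$ {\em waves\/}.
They span the fast space, on which $L^{-1}$ has norm at most one in every $H^s$.
Slow fields $V,V'$ have no vertical velocity, so
\begin{equation}\label{q:Bs}\begin{aligned}
 &|B(V,V')|_1\le C\bigl(|V|_{3/2}|V'|_2+|V|_1|V'|_{5/2}\bigr),
 \qquad|B(V,V')|_1\le C|V|_2|V'|_2,\\
 &|B(V,V')|_{-1}+|B(V',V)|_{-1}\le C|V|_2|V'|.
\end{aligned}\end{equation}

The quadratic part of Ertel's potential vorticity is
\[
 q_2(W):=(\dy_zv-\delta^2\gb_2w)\cdot\sgb\rho-\zeta\,\dy_z\rho.
\]
Writing $\FD$ for the derivative with respect to $W$, we have the identity
\begin{equation}\label{q:ertel}
 q(B(W,W))=u\cdot\gb q-\FD q_2(W)[LW].
\end{equation}
To check it, note that along the linear flow $\dot W=-LW$ one has
$\dot\zeta=-\gb_2\cdot v=\dy_zw$, $\dot\rho=w$ and
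$(\dy_zv-\delta^2\gb_2w)^{\textstyle\cdot}=-\dy_zv^\perp+\gb_2\rho$.
Therefore
\[
 \dot q_2=\zeta\,\gb_2\cdot v+\dy_zv\cdot\sgb w-\dy_zv\cdot\gb_2\rho
        -\dy_zw\,\dy_z\rho,
\]
and this equals $\sgb\cdot(u\cdot\gb v)-\dy_z(u\cdot\gb\rho)-u\cdot\gb q$.

\subsection{Near resonances}

Three waves can resonate, and in a general box the detuning of a triad has no
useful lower bound.
The next lemma says that triads with very small detuning are scarce.
In it, a term with $\sigma_i=0$ is absent, and when $\sigma_i\ne0$ the vertical
wavenumber in that term is assumed to be nonzero.

\begin{lemma}\label{t:count}
There is an absolute constant $\gamma\ge1$ such that the following holds for
$K\ge C$.
Fix $l\in\ZL$ with $|l|\le K$, a vertical wavenumber $|j_3|\le K$, a real
$\Omega$ with $1\le|\Omega|\le K^2$, and $\sigma_1,\sigma_2\in\{0,\pm1\}$, not
both zero.
For $1\le M\le K$, the number of $j=(j',j_3)\in\ZL$ with $|j'|\le M$ and
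\[
 |\sigma_1\omega(j)+\sigma_2\omega(l-j)-\Omega|\le K^{-\gamma}
\]
is at most $CM^{2/3}$.
\end{lemma}

The proof is in Appendix~\ref{s:count}.
We apply the lemma to the cubic form $\Tf(W):=(B(W,W),\Delta^2W)$.
Below, the {\em coefficients\/} of a polynomial in $W$ refer to its expansion in
the normal-mode amplitudes $W_k^\sigma$ and their conjugates.

\begin{lemma}\label{t:res}
For $K\ge C$ and $W=\Pl W$,
\[
 \Tf(W)=\Tf(W^0)+\Tf_{\rm r}(W)+\FD\Nf(W)[LW],\qquad
 |\Tf_{\rm r}(W)|\le C|W|_{9/10}|W|_{5/2}^2,
\]
where $\Nf$ is a cubic form with coefficients bounded by $CK^{\gamma+6}$.
\end{lemma}

\begin{proof}
Expand $\Tf$ in the monomials
$W_j^{\sigma_1}W_k^{\sigma_2}\overline{W_l^{\sigma_3}}$ with $j+k=l$.
The coefficient of such a monomial is at most $C|l|^4|u_j\cdot k|\le CK^6$, where
$u_j$ is the velocity of the unit eigenvector $(j,\sigma_1)$.
Its detuning is $\varpi=\sigma_1\omega(j)+\sigma_2\omega(k)-\sigma_3\omega(l)$.
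Dividing the terms with $|\varpi|>K^{-\gamma}$ by $\im\varpi$ defines $\Nf$.
The terms without waves sum to $\Tf(W^0)$.
The remaining terms form $\Tf_{\rm r}$, and each contains at least two waves
because $\omega\ge1$.

For these terms we claim that $|u_j\cdot k|\le4\max(|k|,|l|)$.
This is clear if $\sigma_1=0$.
Otherwise let $k_*$ be the wave of larger frequency among $k$ and $l$, so that
$\omega(j)\le3\omega(k_*)$.
Incompressibility gives $u_j\cdot k=u_j\cdot k_*$.
Together with $|v_j|^2+\delta^2|w_j|^2\le1$ it also gives $|w_j|\le\omega(j)$.
Thus $|u_j\cdot k|\le|k_*|+3\omega(k_*)|k_{*3}|\le4|k_*|$ by \eqref{q:om}.

Now group the triads by the dyadic sizes $M_1$ and $M_2$ of their smallest and
largest wavevectors.
The two larger wavevectors are comparable to $M_2$, and at least one of them is a
wave.
With that wave fixed, Lemma~\ref{t:count}, summed over the vertical wavenumber,
leaves at most $CM_1^{5/3}$ choices for the smallest wavevector.
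Apply the Cauchy--Schwarz inequality first in the smallest wavevector and then in
the fixed one.
The group contributes at most $CM_2^5M_1^{5/6}|W_{M_1}|\,|W_{M_2}|^2$, where
$W_M$ is the part of $W$ with wavenumbers comparable to $M$.
Since $5/6<9/10$, summation gives the bound.
\end{proof}

\section{Balance at Large Grashof Number}\label{s:bal}

We measure the forcing by
\[
 G:=2+|f|_1/\mu^2\qquad\textrm{and}\qquad G_0:=|f^0|/\mu^2.
\]

\begin{theorem}\label{t:bal}
There are absolute constants $a,b\ge1$, and constants $c,C$ depending only on
$\Dom$, with the following property.
Let $0\le\delta\le\frac12$ and
\begin{equation}\label{q:thr}
 \eps\mu\le c\,G^{-a}.
\end{equation}
Then every solution is strong for
$\mu t\ge C\log[(2+|W(0)|/\mu)/(\eps\mu)]$, and satisfies there
\[
 |W(t)|_{9/4}\le C\mu\,G^b,\qquad|W^\eps(t)|\le C\eps\mu^2\,G^b.
\]
\end{theorem}

\noindent{\bf Remarks.}

\rmk
For fixed $f$, condition \eqref{q:thr} allows the viscosity to vanish as a
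positive power of $\eps$.
The exponents $a$ and $b$ can be computed from the proof.
They are large, and we do not determine their optimal values.

\rmk
The factor $\eps$ and a positive power of $G$ are both necessary.
If $f_v=F\cos(2\pi z/L_3)\,e_x$ and $f_\rho=0$, there is a horizontally uniform,
purely fast steady solution of size comparable to $\eps F$.

\rmk
Under \eqref{q:thr}, $\Att$ is bounded in $H^{9/4}$.
By the usual compactness argument it is a compact invariant subset of $H^2$ which
attracts all solutions.

\subsection{Proof of Theorem~\ref{t:bal}}

By the energy inequality there is a time $T_0\le C\log(2+|W(0)|)$ such that
\begin{equation}\label{q:L2}
 |W(t)|^2+\int_t^{t+1}|W|_1^2\,\mathrm{d}\tau\le CG^2\qquad\textrm{for }t\ge T_0.
\end{equation}
The operator $L$ does not appear in any of the energy identities below.

\medskip\noindent{\em Step 1: a time at which the $H^2$ norm is polynomially
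bounded.}
We use the inequalities
\[
 \|g\|_{L^\infty_zL^2_{xy}}\le C(|g|+|g|^{1/2}|\dy_zg|^{1/2}),\qquad
 \|g\|^2_{L^2_zL^4_{xy}}\le C|g|\,|g|_1,
\]
valid for $g$ of zero mean.
Since $\dy_zw=-\gb_2\cdot v$, they give
\[\begin{aligned}
 |(B(W,W),\dy_z^2W)|&\le C\int|\gb_2W|\,|\dy_zW|^2\\
 &\le C\bigl(|W|_1+|W|_1^{1/2}|\dy_zW|_1^{1/2}\bigr)|\dy_zW|\,|\dy_zW|_1,\\
 |(B(W,W),\Delta W)|&\le C\int\bigl(|\gb W|^3+|\gb_2w|\,|\dy_zW|\,|\gb W|\bigr)\\
 &\le C(|W|_1+|\dy_zW|_1)|W|_1|W|_2\\
 &\qquad+C\bigl(|\dy_zW|\,|\dy_zW|_1|W|_1\bigr)^{1/2}|W|_2^{3/2}.
\end{aligned}\]
So, with $y:=G^2+|\dy_zW|^2$, a strong solution satisfies
\begin{align}
 &\ddt y+|\dy_zW|_1^2\le C(1+|W|_1^2)\,y^2,\label{q:y}\\
 &\ddt|W|_1^2+|W|_2^2\le C\bigl(|W|_1^2+y\,|\dy_zW|_1^2\bigr)|W|_1^2+CG^2.
 \label{q:H1}
\end{align}

Let $h=cG^{-4}$.
By \eqref{q:L2}, some interval $I\subset[T_0,T_0+1]$ of length $2h$ has
$\int_I|W|_1^2\le CG^2h$.
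Its first half contains a time $t_0$ with $|W(t_0)|_1^2\le CG^2$ from which the
energy inequality holds.
If $c$ is small, integrating \eqref{q:y} for $1/y$ gives $y\le CG^2$ from $t_0$
to the end of $I$, and then $\int|\dy_zW|_1^2\le CG^2$.
The coefficient in \eqref{q:H1} is therefore integrable, so the solution does
remain strong throughout this time.

On the second half of $I$, the mean of $|W|_1^2+|\dy_zW|_1^2$ is at most $CG^6$.
We choose a subinterval of length $2h'$, $h'=cG^{-8}$, on which the same is true.
There the coefficient in \eqref{q:H1} has integral at most $C$.
Starting from a time in its first half at which $|W|_1^2\le CG^6$, we get
$\int|W|_2^2\le CG^6$ over its second half.
Hence
\[
 |W(t_1)|_2\le CG^7\qquad\textrm{for some }t_1\in[T_0,T_0+1].
\]

\medskip\noindent{\em Step 2: propagation of the bound.}
We fix
\[
 K:=\eps^{-1/(\gamma+14)},\qquad R:=K^{1/12}.
\]
By taking $a$ large and $c$ small in \eqref{q:thr}, we may assume that $R$
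exceeds any prescribed constant times any prescribed power of $G$.
Consider the maximal interval beginning at $t_1$ on which $W$ is strong and
$|W|_2<R$.
Call a function of time {\em negligible\/} if it has the form $\dot n+r$ with
$|n|,|r|\le CK^{-1/4}$.

Let $\Nf$ be a linear form, or a cubic form supported on triads, with
coefficients at most $CK^{\gamma+6}$.
By \eqref{q:dW},
\[
 \FD\Nf(W^<)[LW^<]=-\eps\ddt\Nf(W^<)
   +\eps\,\FD\Nf(W^<)\bigl[\Pl(f+\Delta W-B(W,W))\bigr].
\]
There are at most $CK^6$ monomials, and the last bracket has norm at most $CR^2$.
So this expression is negligible.

By \eqref{q:B3}, the quantity $(B(W,W),-\Delta W^0)$ differs from its value at
$W^<$ by at most $CK^{-1/2}R^3=CK^{-1/4}$.
By \eqref{q:dual} and \eqref{q:ertel}, its value at $W^<$ is
\[
 (u^<\cdot\gb q^<,q^<)-(\FD q_2(W^<)[LW^<],q^<).
\]
The first term vanishes.
Since $q(LW)=0$, the second is $-\FD\Nf[LW^<]$ with $\Nf=(q_2(W^<),q^<)$.
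Thus
\begin{equation}\label{q:ens}
 \ddt|q|^2+|\gb q|^2\le|f^0|^2+\textrm{negligible},
\end{equation}
and the Poincar\'e and Gronwall inequalities give $|q|\le CG^7$.

Next we estimate the $H^2$ norm.
By \eqref{q:B3}, $|\Tf(W)-\Tf(W^<)|\le CK^{-1/2}R\,|W|_3^2$.
Lemma~\ref{t:res}, \eqref{q:Bs} and interpolation give
\[
 |\Tf(W^{0<})|\le C|q|^{5/4}|W|_3^{7/4},\qquad
 |\Tf_{\rm r}(W^<)|\le C|W|^{31/30}|W|_3^{59/30}.
\]
Both powers of $|W|_3$ are less than two.
By Young's inequality,
\[
 \ddt|W|_2^2+|W|_3^2\le C\bigl(G^2+|q|^{10}+|W|^{62}\bigr)+\textrm{negligible}.
\]
Hence $|W|_2\le CG^{35}<R/2$, and the maximal interval is $[t_1,\infty)$.

We have $|\ex^{-t\Lambda}g|_{9/4}\le Ct^{-7/8}|g|_{1/2}$, and
$|B(W,W)|_{1/2}\le C|W|_2^2$ by \eqref{q:B1}.
Duhamel's formula and the slow component of \eqref{q:dW} now give
\begin{equation}\label{q:R1}
 |W(t)|_{9/4}\le R_1:=CG^{70},\qquad|\dy_tW^0(t)|\le CR_1^2
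 \qquad\textrm{for }t\ge t_1+1.
\end{equation}

\medskip\noindent{\em Step 3: the waves become small.}
The fast energy obeys
\[
 \tfrac12\ddt|W^\eps|^2+|W^\eps|_1^2=(f,W^\eps)+(B(W,W),W^0).
\]
Up to an error $CK^{-1/4}$ we may replace $W$ by $W^<$ on the right.
Since $(\sgb\psi\cdot\gb_2q,\psi)=0$, the right-hand side then becomes
\[
 (f,W^{\eps<})-(u^{\eps<}\cdot\gb q^<,\psi^<)+(\FD q_2(W^<)[LW^<],\psi^<).
\]
Each term has the form $\FD\Nf[LW^<]$.
For the first two, $\Nf$ is obtained by replacing $W^{\eps<}$ with
$L^{-1}W^{\eps<}$.
So the right-hand side is negligible, and $|W^\eps|\le CK^{-1/8}$ for
$t\ge T_1:=t_1+1+C\log K$.

From now on $\sm$ denotes any quantity bounded by $CG^n\eps^\theta$, with
absolute constants $n$ and $\theta>0$ that may change from line to line.
Finitely many such quantities can be made as small as we wish by the choice of
$a$ and $c$.
Interpolation with \eqref{q:R1} gives
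\begin{equation}\label{q:small}
 |W^\eps(t)|_{17/8}\le\sm\qquad\textrm{for }t\ge T_1.
\end{equation}

\medskip\noindent{\em Step 4: damping of waves.}
The following lemma will be used again in Section~\ref{s:dim}.

\begin{lemma}\label{t:damp}
Let $t\ge T_1$ and let $\tilde W$ be either $W$ or $W^0$.
Suppose that a fast field $Y\in L^2_{\rm loc}H^1$ solves
\[
 \dy_tY+\Lambda Y+\Pe\bigl[B(W,Y)+B(Y,\tilde W)\bigr]=g,
 \qquad g\in L^2_{\rm loc}H^{-1}.
\]
Then the quadratic form $E(Y):=|Y|^2+2\eps\,(q_2(Y^<),\psi^<)$ satisfies
\[
 \tfrac12|Y|^2\le E(Y)\le\tfrac32|Y|^2,\qquad
 \tfrac12\ddt E(Y)+\tfrac34|Y|_1^2\le C|g|_{-1}^2.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|(q_2(Y^<),\psi^<)|\le CK^2R_1|Y|^2$.
For the second, we start from
\[
 \tfrac12\ddt|Y|^2+|Y|_1^2+(B(Y,\tilde W),Y)=(g,Y).
\]
By \eqref{q:B2} and \eqref{q:small}, replacing $\tilde W$ by $W^0$ costs at most
$\sm|Y|_1^2$.
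If a triad in $(B(Y,W^0),Y)$ has a wavenumber above $K$, then its second or third
wavenumber exceeds $K/2$.
By \eqref{q:B2}, these triads contribute at most $CR_1K^{-1/8}|Y|_1^2$.
Since $q(Y)=0$, the remaining ones give, by \eqref{q:dual} and \eqref{q:ertel},
\[
 (B(Y^<,W^{0<}),Y^<)=-(B(Y^<,Y^<),W^{0<})=-(\FD q_2(Y^<)[LY^<],\psi^<).
\]
The equation for $Y$ shows that $LY^<=-\eps\dy_tY^<+\eps h$, with
$|h|\le CK(|g|_{-1}+R_1|Y|_1)$.
Using \eqref{q:R1} to bound $\dy_t\psi^<$, we find that the last expression is
\[
 \eps\ddt(q_2(Y^<),\psi^<)+O\bigl(\eps K^4R_1^2\,|Y|_1(|Y|_1+|g|_{-1})\bigr).
\]
Since $\eps K^4R_1^2\le\sm$, the claim follows.
\end{proof}

We apply the lemma with $\tilde W=W^0$ to $Y=W^\eps-U$, where
\[
 U:=\eps L^{-1}\Pe\bigl[f-B(W^0,W^0)\bigr]
\]
is the usual first-order balance relation \cite{leith}.
Here $g=-\dy_tU+\Delta U-\Pe[B(W,U)+B(U,W^0)]$.
By \eqref{q:B2}, \eqref{q:Bs} and \eqref{q:R1}, $|U|_1+|g|_{-1}\le C\eps R_1^3$.
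So $|W^\eps|\le C\eps R_1^3$ after a further time $C\log(1/\eps)$.
This proves Theorem~\ref{t:bal}.\qed

\section{Degrees of Freedom}\label{s:dim}

The mean dissipation rate of potential enstrophy on the attractor, and the
corresponding wavenumber, are
\[
 \eta:=\limsup_{t\to\infty}\,\sup_{W(0)\in\Att}\frac{\mu}{t\,|\Dom|}
     \int_0^t|\gb q|^2\,\mathrm{d}\tau,\qquad k_\eta:=(\eta/\mu^3)^{1/6}.
\]
We write $\dim_H$ and $\dim_F$ for the Hausdorff and fractal (upper box)
dimensions in $L^2$.

\begin{theorem}\label{t:dim}
Let $0\le\delta\le\frac12$.
The constants $a$ and $c$ can be chosen so that \eqref{q:thr} implies
\[
 \dim_H\Att\le\dim_F\Att\le C(1+k_\eta^3)\le C'(1+G_0).
\]
Conversely, for each large $s\in(2\pi/L_2)\mathbb{N}$, the forcing
$f_v=8\mu^2s^3\sin(sy)\,e_x$, $f_\rho=0$ gives
\[
 \dim_H\Att\ge c\,G_0\qquad\textrm{whenever }\eps\mu\le c\,G_0^{-2/3}.
\]
All constants depend only on $\Dom$.
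\end{theorem}

Solutions of \eqref{q:sys} that are independent of $z$, with $w=\rho=0$, solve
the two-dimensional Navier--Stokes equations for every $\eps$ and $\delta$.
For those equations we define $k_\eta$ and $G_0$ as above, with $q=\zeta$,
$f^0=f$ and $\Dom$ the periodic rectangle.

\begin{theorem}\label{t:2d}
Let $\Att_2$ be the global attractor of the Navier--Stokes equations for
mean-zero velocity fields on a periodic rectangle, with viscosity $\mu$ and a
steady mean-zero force $f\in L^2$.
Then
\[
 \dim_F\Att_2\le C(1+k_\eta^2)\le C'(1+G_0^{2/3}),
\]
with constants depending only on the rectangle.
\end{theorem}

\noindent{\bf Remarks.}

\rmk
For the forcings in Theorem~\ref{t:dim}, $G_0$ is comparable to $s^3$ and $G$ to
$s^4$.
Under \eqref{q:thr} both halves of the theorem apply, and the dimension is
comparable to $k_\eta^3$ and to $G_0$.
The order in Theorem~\ref{t:2d} is attained by Liu's examples \cite{liu}.

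\rmk
The upper bound does not involve $\eps$, $\delta$ or the ageostrophic part of the
forcing.
We do not assume that the waves are functions of the slow variable.
They are counted in the volume estimate, and affect only the constant.

\rmk
The proof also bounds every sum of leading Lyapunov exponents by $C\mu k_\eta^5$,
which is at most $C\mu(1+G_0)^{5/3}$.
This order is attained too, since the steady state in \S\ref{s:low} has $cs^3$
eigenvalues with real part at least $c\mu s^2$.

\subsection{A trace inequality}\label{s:trace}

In this subsection $\Dom$ is a periodic box of dimension $d=2$ or $3$.

\begin{lemma}\label{t:trace}
Let $Z_1,\dots,Z_N\in H^1(\Dom;\mathbb{R}^n)$, $n\le5$, have zero mean and satisfy
\[
 \tfrac12\sum c_i^2\le\Bigl|\sum c_iZ_i\Bigr|^2\le2\sum c_i^2
 \qquad\textrm{for all real }c_i.
\]
Let $\vfi_i$ be the first component of $Z_i$, $v_i:=\sgb\Delta^{-1}\vfi_i$ and
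$\Df:=\sum|\gb Z_i|^2$.
Then, for every $q\in H^1$,
\begin{equation}\label{q:trace}
 -\tfrac12\Df-\sum_i(v_i\cdot\gb_2q,\vfi_i)
 \le-cN^{(d+2)/d}+C\,|\gb q|^{(d+2)/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $e_k=|\Dom|^{-1/2}\ex^{\im k\cdot x}$, let hats denote coefficients in this
basis, and put $n_k:=\sum_i|\hat Z_i(k)|^2$.
The upper bound in the hypothesis gives the Bessel inequality
$\sum_i|(Z_i,g)|^2\le2|g|^2$ for all $g$.
Hence
\[
 n_k\le10,\qquad\sum_kn_k\ge N/2,\qquad\sum_k|k|^2n_k=\Df.
\]
At most $C\kappa^d$ nonzero wavevectors have $|k|\le\kappa$, so
$\Df\ge cN^{(d+2)/d}$.

Write $v_i=\sum_k\hat\vfi_i(k)\,m(k)\,e_k$, where $|m(k)|\le1/|k|$.
For each fixed $k$ we apply the Cauchy--Schwarz inequality in $i$, and then
Bessel's inequality to the function $(m(k)\cdot\gb_2q)\,e_k$.
This gives
\[
 \Bigl|\sum_i(v_i\cdot\gb_2q,\vfi_i)\Bigr|
 \le\sum_k\Bigl|\sum_i\hat\vfi_i(k)\int(m(k)\cdot\gb_2q)\,e_k\,\vfi_i\Bigr|
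 \le C|\gb q|\sum_k\frac{n_k^{1/2}}{|k|}.
\]
For any $\kappa\ge c$,
\[
 \sum_k\frac{n_k^{1/2}}{|k|}
 \le C\sum_{0<|k|\le\kappa}\frac1{|k|}
   +\Df^{1/2}\Bigl(\sum_{|k|>\kappa}\frac1{|k|^4}\Bigr)^{1/2}
 \le C\kappa^{d-1}+C\Df^{1/2}\kappa^{(d-4)/2}.
\]
We take $\kappa=\Df^{1/(d+2)}$.
The sum over $i$ is then at most
\[
 C|\gb q|\,\Df^{(d-1)/(d+2)}\le\tfrac14\Df+C|\gb q|^{(d+2)/3},
\]
and \eqref{q:trace} follows.
\end{proof}

The argument of \cite{cft} applies the Cauchy--Schwarz inequality in $i$ at each
point of space.
This introduces $\sum_i|v_i(x)|^2$, which can be of order $\log N$ when $d=2$.
Applying it at each wavevector avoids that quantity.

We shall use the following theorem \cite[Theorem~V.3.3]{temam}.
Suppose that a semiflow on a Hilbert space is uniformly differentiable on a
compact invariant set, with derivatives uniformly bounded for $0\le t\le1$.
Let $\bar\omega_N(t)$ be the supremum over that set of the factor by which the
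linearised flow expands $N$-dimensional volumes, and let
$\Sigma_N:=\lim_{t\to\infty}t^{-1}\log\bar\omega_N(t)$.
If $N\ge2$ and $\Sigma_N<0$, the set has fractal dimension at most
$N\max_{j<N}\bigl(1+(\Sigma_j)_+/|\Sigma_N|\bigr)$.

Suppose now that the logarithmic growth rate of $N$-volumes is bounded by the
right-hand side of \eqref{q:trace}.
Since $(d+2)/3\le2$, averaging in time with H\"older's inequality gives
\begin{equation}\label{q:Sig}
 \Sigma_N\le-cN^{(d+2)/d}+Ck_\eta^{d+2}\qquad\textrm{for all }N.
\end{equation}
Take the least $N\ge2$ for which the first term is at least twice the second in
size.
Then $\Sigma_N<0$ and $\Sigma_j\le|\Sigma_N|$ for all $j$.
So the dimension is at most $2N\le C(1+k_\eta^d)$.

\subsection{Proof of Theorem~\ref{t:2d}}\label{s:2d}

The semiflow is uniformly differentiable on $\Att_2$ in the $L^2$ norm of the
vorticity \cite{cft,temam}.
A vorticity perturbation $\vfi$, with velocity $v_\vfi=\sgb\Delta^{-1}\vfi$, obeys
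\[
 \dy_t\vfi+v\cdot\gb\vfi+v_\vfi\cdot\gb\zeta=\Delta\vfi.
\]
The logarithmic growth rate of an $N$-volume is therefore
$-\Df-\sum_i(v_i\cdot\gb\zeta,\vfi_i)$, where the $\vfi_i$ form an orthonormal
basis of the evolving $N$-plane.
Lemma~\ref{t:trace} with $Z_i=\vfi_i$ gives \eqref{q:Sig} for $d=2$.
This bounds the dimension in $H^1$, and hence in $L^2$.
Finally, the enstrophy inequality $\ddt|\zeta|^2+|\gb\zeta|^2\le|f|^2$ gives
$k_\eta^6\le CG_0^2$.\qed

\subsection{Proof of Theorem~\ref{t:dim}: the upper bound}

On $\Att$, the estimates \eqref{q:ens}--\eqref{q:small} and Lemma~\ref{t:damp}
hold at all times.
Averaging \eqref{q:ens} gives $|\Dom|k_\eta^6\le G_0^2+1$.
It remains to prove differentiability and \eqref{q:Sig} for $d=3$.
With $\Bl_VZ:=B(V,Z)+B(Z,V)$, the linearised equation is
\begin{equation}\label{q:lin}
 \dy_tZ+\Lambda Z+\Bl_WZ=0.
\end{equation}
By \eqref{q:B2}, $|\Bl_WZ|\le CR_1|Z|_1$.
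So \eqref{q:lin} is well posed in $L^2$, its solutions lie in
$C_tH^1\cap L^2_tH^2$ for positive times, and its time-one map is bounded from
$L^2$ to $H^1$, uniformly on $\Att$.

Let $V$ be the difference of two solutions on $\Att$.
On bounded time intervals, and with constants that may now depend on $R_1$, the
energy estimate gives $\sup|V|^2+\int|V|_1^2\le C|V(0)|^2$.
Also
\[
 |B(V,V)|\le C|V|_{17/8}|V|_1\le C|V|^{1/18}|V|_1.
\]
If $Z$ solves \eqref{q:lin} with $Z(0)=V(0)$, then $V-Z$ solves it with the source
$-B(V,V)$.
Hence $|V-Z|\le C|V(0)|^{19/18}$, which is uniform differentiability.

We now construct the metric.
For a solution $Z$ of \eqref{q:lin}, put
\[
 X:=Z^0,\qquad\vfi:=q(X),\qquad
 \Gamma X:=-L^{-1}\Pe\Bl_{W^0}X,\qquad Y:=Z^\eps-\eps\Gamma X.
\]
Thus $Y$ is the part of the perturbation that departs from first-order balance.
It satisfies the equation of Lemma~\ref{t:damp} with $\tilde W=W$ and
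\[
 g=-\Pe\Bl_{W^\eps}X
   -\eps\bigl[\dy_t(\Gamma X)-\Delta\Gamma X+\Pe\Bl_W\Gamma X\bigr].
\]
By \eqref{q:Bs}, \eqref{q:R1} and the slow component of \eqref{q:lin},
\[\begin{aligned}
 &|\Gamma X|_1\le CR_1|X|_2,\qquad
  |\dy_t(\Gamma X)|_{-1}\le CR_1^2|X|_2+CR_1|\dy_tX|,\\
 &|\dy_tX|\le|X|_2+CR_1|Z|_1\le CR_1^2\,(|X|_2+|Y|_1).
\end{aligned}\]
Together with \eqref{q:B2} and \eqref{q:small}, these give
$|g|_{-1}\le\sm(|X|_2+|Y|_1)$.
So
\begin{equation}\label{q:Yest}
 \tfrac12\ddt E(Y)+\tfrac34|Y|_1^2\le\sm\,(|X|_2^2+|Y|_1^2).
\end{equation}

Polarising \eqref{q:ertel} on slow fields gives
\[
 q(\Bl_{W^0}X)=\sgb\psi\cdot\gb_2\vfi+v_\vfi\cdot\gb_2q,\qquad
 v_\vfi:=\sgb\Delta^{-1}\vfi.
\]
The rest of $\Bl_WZ$ is $\Bl_{W^\eps}X+\Bl_W(Y+\eps\Gamma X)$, which has norm at
most $\sm|X|_2+CR_1|Y|_1$.
Testing \eqref{q:lin} with $-\Delta X$, we obtain
\begin{equation}\label{q:Xest}
 \tfrac12\ddt|\vfi|^2+|X|_2^2
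 \le-(v_\vfi\cdot\gb_2q,\vfi)+\sm|X|_2^2+CR_1|Y|_1|X|_2.
\end{equation}
Let $\Theta$ be a large constant times $R_1^2$, and define
\[
 Q_t(Z):=|\vfi|^2+\Theta\,E(Y).
\]
We add $\Theta$ times \eqref{q:Yest} to \eqref{q:Xest}.
The last term of \eqref{q:Xest} is absorbed by the choice of $\Theta$, and
$\Theta\sm$ is again of the form $\sm$.
Since $|X|_2=|\gb\vfi|$, the result is
\begin{equation}\label{q:Q}
 \tfrac12\ddt Q_t(Z)\le-\tfrac12\bigl(|\gb\vfi|^2+\Theta|Y|_1^2\bigr)
   -(v_\vfi\cdot\gb_2q,\vfi).
\end{equation}
The large constants $R_1$ and $\Theta$ no longer multiply the source term.

Take $N$ solutions of \eqref{q:lin}, and let $\mathcal{V}(t)$ be the square root
of their Gram determinant with respect to $Q_t$.
At almost every time at which $\mathcal{V}>0$, the derivative of
$\log\mathcal{V}$ is the sum of $\frac12\ddt Q_t$ over $N$ fixed linear
combinations of them that are $Q_t$-orthonormal at that time.
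By Lemma~\ref{t:damp}, the corresponding fields $(\vfi_i,\Theta^{1/2}Y_i)$
satisfy the hypothesis of Lemma~\ref{t:trace}.
So \eqref{q:Q} gives
\[
 \ddt\log\mathcal{V}\le-cN^{5/3}+C|\gb q|^{5/3}.
\]
We have $c|Z|^2\le Q_t(Z)\le C\Theta|Z|_1^2$, and the time-one map sends $L^2$
boundedly into $H^1$.
Integrating from time $1$, we see that the same bound holds for the growth of
$L^2$ volumes, up to a factor independent of $t$.
This proves \eqref{q:Sig} and the upper bound.

\subsection{Proof of Theorem~\ref{t:dim}: the lower bound}\label{s:low}

The given forcing has the slow steady solution $v=8s\sin(sy)\,e_x$, $w=\rho=0$.
We show that it has at least $cs^3$ unstable directions.

The linearisation about it leaves invariant each sector of the complexified phase
space with wavevectors $s(\alpha,r+n,\pm m)$, $n\in\mathbb{Z}$.
The amplitudes at $-m$ are determined by those at $m>0$ through the symmetry in
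$z$.
After rescaling space by $s$ and time by $s^2$, the generator in a sector is
\[
 \Delta-L/\eps'-\Bl,\qquad\eps':=\eps s^2,
\]
where $\Bl$ is the linearisation of $B$ about $8\sin y\,e_x$.
The operator $\Bl$ is bounded uniformly for bounded $\alpha$, since it involves
only $\dy_x$ and multiplication.

Consider first the slow block $\Delta-\Pz\Bl\Pz$.
By \eqref{q:ertel}, it acts on the potential vorticity as
$\Delta-8\sin y\,\dy_x(1+\Delta^{-1})$.
At $(\alpha,r,m)=(\frac12,0,\frac12)$ its eigenvalue problem is
\[
 (\lambda+\kappa_n)\vfi_n+2(d_{n-1}\vfi_{n-1}-d_{n+1}\vfi_{n+1})=0,\qquad
 \kappa_n=n^2+\tfrac12,\quad d_n=1-\frac1{\kappa_n}.
\]
Here $d_0=-1$, $d_1=\frac13$, $d_2=\frac79$, and $d_n>0$ for $n\ne0$.
We seek a solution with $\lambda>0$, $\vfi_0=1$ and $\vfi_{-n}=(-1)^n\vfi_n$.
In the variables $\sqrt{d_n}\,\vfi_n$, the equations for $n\ge1$ have the matrix
$\lambda+\mathrm{diag}(\kappa_n)+S$, with $S$ bounded, real and skew-symmetric.
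Let $g_i(\lambda)$ be the first diagonal entry of the inverse of this matrix
restricted to $n\ge i$.
Then
\[
 0<g_i\le\frac1{\lambda+\kappa_i},\qquad
 g_1=\frac1{\lambda+\kappa_1+4d_1d_2g_2},\qquad\vfi_1=2g_1.
\]
The equation for $n=0$ becomes $\lambda+\frac12=\frac83\,g_1(\lambda)$.
At $\lambda=0$ the right-hand side is at least
$\frac83\bigl(\frac32+\frac{56}{243}\bigr)^{-1}>\frac12$, and it tends to zero as
$\lambda\to\infty$.
Hence there is an eigenvalue $\lambda_0>0$.
It is isolated, since the resolvent is compact.

We fix a small circle around $\lambda_0$, lying in the right half-plane and
avoiding the spectrum of this block.
For $\lambda$ on or inside it and $\eps'$ small, \eqref{q:om} shows that
$(\lambda-\Delta+L/\eps')^{-1}$ has norm at most $2\eps'$ on the fast space.
The fast block of the full operator is therefore invertible, with inverse
$O(\eps')$.
By the Schur complement formula, the slow--slow block of the full resolvent is
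\[
 \bigl(\lambda-\Delta+\Pz\Bl\Pz+O(\eps')\bigr)^{-1}.
\]
In the coordinates $\vfi_n$, this converges in norm on the circle to the
resolvent just considered as
$(\alpha,r,m,\eps')\to(\frac12,0,\frac12,0)$, uniformly in $\delta$.
Its integral around the circle is thus nonzero for nearby parameters.
So the sector contains an eigenvalue inside the circle.

A fixed small neighbourhood of $(\frac12,0,\frac12)$ contains at least $cs^3$
points of $s^{-1}\ZL$, and they label distinct sectors.
For $\eps s^2\le c$, the steady state therefore has an unstable subspace of
dimension at least $cs^3$.
The operator $\Lambda$ is sectorial, and $B$ maps $H^{3/2}\times H^{3/2}$ to
$L^2$.
So there is a local unstable manifold which is a graph over that subspace
\cite{henry}.
Its points lie on solutions that are bounded for all time, so it is contained in
$\Att$.
Hence $\dim_H\Att\ge cs^3\ge cG_0$.\qed

\appendix

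\section{}\label{s:count}

\noindent{\bf Proof of Lemma~\ref{t:count}.}
In this proof, $K^{O(1)}$ and $K^{-O(1)}$ denote powers of $K$ with absolute
exponents that do not depend on $\gamma$.
Constants depending on $\Dom$ are absorbed by taking $K$ large.
We identify $j'$ with its integer coordinates $x\in\mathbb{Z}^2$, and let
$\mathcal{S}$ be the set to be counted.

Write $\sigma_1^2\omega(j)^2=p_1/p_2$ and $\sigma_2^2\omega(l-j)^2=r_1/r_2$,
using the numerator and denominator in \eqref{q:om}, or $0/1$ for an absent term.
These are polynomials in $x$ of degree at most two.
Exchanging the two pairs if necessary, we may assume that $p_1\not\equiv0$.
Put
\[\begin{aligned}
 F&:=(p_2r_2)^2\prod_{\pm,\pm}\Bigl(\Omega\pm\sqrt{p_1/p_2}\pm\sqrt{r_1/r_2}\Bigr)
   =J^2-4\Omega^2p_1p_2r_2^2,\\
 J&:=\Omega^2p_2r_2+p_1r_2-p_2r_1.
\end{aligned}\]
Then $F$ has degree at most eight, and $|F|\le K^{O(1)-\gamma}$ on $\mathcal{S}$.

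\medskip
({\bf a})~{\em $F$ is not small along any line.}
Consider a line $x_0+\tau h$, where $x_0$ and $h\ne0$ are integer vectors of size
at most $CK$.
Along it,
\[
 p_1=m^2+d^2+\ell^2(\tau-\tau_0)^2,\qquad
 p_2=m^2+\delta^2\bigl(d^2+\ell^2(\tau-\tau_0)^2\bigr),
\]
with real parameters satisfying $c\le|m|,\ell\le CK$ and $|d|,|\tau_0|\le CK$.
At the complex zero $\tau_+=\tau_0+\im(m^2+d^2)^{1/2}/\ell$ of $p_1$, we have
$|p_1'|\ge c$ and $p_2=(1-\delta^2)m^2\ge c$.
The derivatives $p_1''$ and $p_2'$ are at most $CK^2$ nearby.
So on the disc $|\tau-\tau_+|\le8K^{-5}$ we have $|p_1|\ge c|\tau-\tau_+|$ and
$|p_2|\ge c$.

The polynomial $r_2$ has at most two zeros, and $r_2(0)\ge c$.
One of the three circles around $\tau_+$ with radii $2K^{-5}$, $5K^{-5}$ and
$8K^{-5}$ stays at distance at least $K^{-5}$ from these zeros.
Factoring $r_2$ shows that $|4\Omega^2p_1p_2r_2^2|\ge K^{-O(1)}$ on this circle.
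Inside it, $p_1p_2r_2^2$ has an odd number of zeros, counted with multiplicity.
But $J^2$ has an even number, unless it vanishes identically.
By Rouch\'e's theorem, $|F|\ge K^{-O(1)}$ somewhere on the circle.
Consequently the restriction of $F$ to the line has a coefficient of size at
least $K^{-O(1)}$, and so does $F$ itself.

Suppose that a line contains nine points of $\mathcal{S}$.
Taking $h$ primitive, they correspond to distinct integers $|\tau|\le CK$.
Lagrange interpolation then bounds all coefficients of the restriction by
$K^{O(1)-\gamma}$.
For large $\gamma$ this is impossible, so every line contains at most eight points
of $\mathcal{S}$.

\medskip
({\bf b})~{\em $\mathcal{S}$ lies on an algebraic curve.}
Form the matrix of values on $\mathcal{S}$ of the $45$ monomials of degree at most
eight.
Its entries are integers of size at most $K^{O(1)}$.
If it had rank $45$, some $45\times45$ minor would have modulus at least one.
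Cramer's rule would then bound all coefficients of $F$ by $K^{O(1)-\gamma}$,
contradicting ({\bf a}) for large $\gamma$.
Hence a nonzero real polynomial of degree at most eight vanishes exactly on
$\mathcal{S}$.

\medskip
({\bf c})~{\em Counting.}
Factor this polynomial over $\mathbb{C}$.
A factor that is not proportional to a real polynomial has boundedly many real
zeros, by B\'ezout's theorem applied to it and its conjugate.
A real linear factor accounts for at most eight points, by ({\bf a}).
For the others we use the theorem of Bombieri and Pila \cite{bp}: an absolutely
irreducible real plane curve of degree $n\ge2$ has at most
$C_{n,\theta}M^{1/n+\theta}$ integer points in a square of side $M\ge1$, for any
$\theta>0$ and uniformly in its coefficients.
Taking $\theta=1/6$ gives $\#\mathcal{S}\le CM^{2/3}$.\qed

\end{document}
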